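\documentclass{amsart}
\usepackage{amssymb}
\usepackage[left=3.3cm, right=3.3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{conjecture}[proposition]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title[Algebraic degeneracy of transcendental maps]{Algebraic degeneracy of transcendental maps to varieties of general type via Green-Griffiths jet spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

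\begin{abstract}
We prove the analogues of the Green-Griffiths conjecture and of the sharp Griffiths-Vojta inequality for meromorphic maps whose source carries a \emph{parabolic} homology class. The target is an arbitrary projective manifold and the rank of the map is arbitrary. Possible sources include Cousin groups and any neighbourhood of a compact curve along which the tangent bundle is nef. The proof combines jet differentials, an algebraicity criterion and the residue theorem. The case of a general entire curve is not settled here.
\end{abstract}

\maketitle

\section{Introduction}

A projective manifold of general type, for instance a smooth hypersurface of degree $d\geq n+3$ in $\PP^{n+1}$, is expected to contain no Zariski dense entire curve. This expectation also has a quantitative form.

\begin{conjecture}\label{conj}
Let $X$ be a projective manifold of positive dimension, $A$ an ample line bundle, and $f:\C\to X$ a holomorphic map with Zariski dense image.
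\begin{enumerate}
\item \emph{(Green-Griffiths \cite{GG80}, Lang \cite{Lan86})} $X$ is not of general type.
\item \emph{(Griffiths \cite{Gri72}, Vojta \cite{Voj11})} For every simple normal crossing divisor $D$, one has
\[ T_f(r,K_X+D)\leq N^{(1)}_f(r,D)+o(T_f(r,A)) \]
outside a set of radii of finite measure.
\end{enumerate}
\end{conjecture}

Much of the progress has concerned generic hypersurfaces, or surfaces.

\begin{theorem}\label{thm:known}
The following statements are known.
\begin{enumerate}
\item \emph{(B\'erczi-Kirwan \cite{BK24}, Cadorel \cite{Cad24}, after \cite{DMR10})} The first item holds for a generic hypersurface of $\PP^{n+1}$ whose degree exceeds a polynomial in $n$.
\item \emph{(Guo-Hou-Xie \cite{GHXa})} For large $n$, almost every hypersurface of degree $d\geq 2n$ in $\PP^{n+1}$ is hyperbolic.
\item \emph{(Guo-Hou-Xie \cite{GHXb,GHXc}, after McQuillan \cite{McQ98})} Both items hold if $\dim X=2$.
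\end{enumerate}
\end{theorem}

Far less is known on an arbitrary manifold of general type of dimension at least three. By Demailly's theorem \cite{Dem11}, its entire curves satisfy algebraic differential equations. These equations cannot suffice, because their common zero locus may project onto $X$ \cite{DR15}. The theorem of Kobayashi and Ochiai \cite{KO75} also applies to every $X$ of general type, but only to maps of rank $\dim X$, for which pluricanonical forms can be pulled back.

In this article, we leave both $X$ and the rank arbitrary, and we put a condition on the source.

\begin{definition}
Let $V$ be a connected complex manifold. A class $\alpha\in H_2(V,\R)$ is \emph{parabolic} if
\[ H^0(V,\Omega_V^{\otimes m}\otimes L)=0 \]
for all $m\geq0$ and all line bundles $L$ with $L\cdot\alpha<0$.
\end{definition}

The manifold $V$ need not be compact, K\"ahler or complete. It can be an arbitrarily small neighbourhood of an elliptic curve with flat normal bundle. Such a surface can have a Zariski dense image in a projective manifold of arbitrarily large dimension (Remark~\ref{rem:dense}). Our main result is the following.

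\begin{theorem}\label{thm:main}
Let $\alpha$ be a parabolic class on $V$. Let $X$ be a projective manifold and $\varphi:V\dashrightarrow X$ a meromorphic map with Zariski dense image.
\begin{enumerate}
\item One has $H^0(X,\Omega_X^{\otimes m}\otimes L)=0$ for all $m\geq 0$ and all $L$ with $\varphi^*L\cdot\alpha<0$.
\item For every simple normal crossing divisor $D\subset X$, possibly empty,
\[ \varphi^*(K_X+D)\cdot\alpha\ \leq\ (\varphi^*D)_{\mathrm{red}}\cdot\alpha . \]
\end{enumerate}
\end{theorem}

Recall that a \emph{Cousin group} is a quotient of $\C^r$ by a discrete subgroup on which all holomorphic functions are constant.

\begin{corollary}\label{cor:main}
Let $X$ be a projective manifold of general type and positive dimension, for example any smooth hypersurface of degree $d\geq n+3$ in $\PP^{n+1}$. The image of a holomorphic map $\varphi:V\to X$, with $V$ connected, lies in a proper algebraic subset in each of the following cases:
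\begin{enumerate}
\item $V$ contains an irreducible compact curve $C$ such that $T_V|_C$ is nef and $\varphi|_C$ is not constant;
\item $T_V$ is globally generated, $\varphi$ is an immersion, and $V$ contains a non-constant entire curve with relatively compact image;
\item $V$ is a Cousin group.
\end{enumerate}
Moreover, any projective manifold that receives a Zariski dense meromorphic map from a Cousin group has Kodaira dimension at most zero and is special in the sense of \cite{Cam04}.
\end{corollary}

This proves the first item of Conjecture~\ref{conj} for the entire curves that factor through one of these maps. \emph{It does not prove the conjecture itself}, since $H_2(\C,\R)=0$. Remark~\ref{rem:C} describes the main obstacle.

\medskip

The proof takes place in the field generated by the derivatives of $\varphi$ on the Green-Griffiths jet spaces of $V$. Suppose that some space of K\"ahler differentials of this field has positive degree. Jet differentials then produce a finite-dimensional space of positive degree that is stable under differentiation. We show that its natural connection has no singularity along the divisors seen by $\alpha$. The residue theorem forces its degree to be zero.

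Several ingredients come from earlier work. The averaging over jet orders is Demailly's \cite{Dem11}; see \cite{Cad26} for an algebraic treatment. Proposition~\ref{prop:jets} is a version of \cite[Proposition~2.3]{GHXc}, from which we take the idea of using one auxiliary polynomial for finitely many bases. The algebraicity argument adapts those of Bost \cite{Bos01}, Bogomolov-McQuillan \cite{BM16} and Campana-P\u{a}un \cite{CP19} to infinite transcendence degree. Residues of the Bott connection were applied to entire curves on foliated surfaces by McQuillan \cite{McQ98} and Brunella \cite{Bru99}, after a resolution of singularities. Proposition~\ref{prop:finite} takes the place of this resolution, in any dimension.

\subsection{Organization of the article}
\begin{enumerate}
\item Section~\ref{sec:prelim}: we give examples of parabolic classes and define the degree of a space of differentials.
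\item Section~\ref{sec:statement}: we state four propositions and deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.
\item Section~\ref{sec:computations}: we prove the four propositions.
\item Section~\ref{sec:annex}: an annex contains two elementary estimates, on simplexes and on formal solutions of differential equations.
\end{enumerate}

\section{Parabolic classes, jet spaces and degrees}\label{sec:prelim}

\subsection{Examples of parabolic classes}

\begin{lemma}\label{lem:examples}
The following classes are parabolic:
\begin{enumerate}
\item the class of an irreducible compact curve $C\subset V$ such that $T_V|_C$ is nef;
\item the class of a compactly supported closed positive current $T$ of bidimension $(1,1)$, if $T_V$ is globally generated.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ be a non-zero section of $\Omega_V^{\otimes m}\otimes L$.

(1) Let $j$ be the vanishing order of $\sigma$ at a general point of $C$. The $j$-th differential of $\sigma$ is a non-zero section of $\Omega_V^{\otimes(m+j)}\otimes L$ on the normalization of $C$. Tensor powers of a nef bundle are nef, so $L\cdot C\geq0$.

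(2) After contracting with vector fields, we may assume $m=0$. Choose finitely many vector fields generating $T_V$ near the support of $T$. Let $g_a$ be the composition of their flows for a small multi-time $a$. The maps $a\mapsto g_a(x)$ are submersions. Hence a smooth average of the currents $g_a^*[\operatorname{div}\sigma]$ is a smooth semipositive form representing $c_1(L)$ near the support of $T$. Thus $L\cdot T\geq 0$.
\end{proof}

\begin{remark}\label{rem:dense}
Let $V$ be the total space of a non-torsion line bundle of degree zero on an elliptic curve. The zero section has a parabolic class. If $L$ is the pull-back of a very ample bundle, then $H^0(V,L)$ has infinite dimension. The values of sections can therefore be prescribed at arbitrarily many suitable points. By Baire's theorem, $N+1$ generic sections satisfy no homogeneous relation. So a neighbourhood of the zero section has a Zariski dense holomorphic image in $\PP^N$, for every $N$.
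\end{remark}

\subsection{Places on the jet spaces}

From now on $\alpha$ is a parabolic class on $V$, and $\dim V>0$. Let $V_k\to V$ be the bundle of $k$-jets of holomorphic germs $(\C,0)\to V$. Its fibres are affine spaces, so $H_2(V_k,\R)=H_2(V,\R)$. Let $\cM$ be the union of the fields of meromorphic functions of the $V_k$.

Local coordinates $x_i$ on $V$ give coordinates $x_i^{(s)}$ on the jet spaces, with dual vector fields $\partial_{i,s}$. The total derivative $\partial$ acts on $\cM$, and
\begin{equation}\label{eq:bracket}
\partial=\sum_{i,s}x_i^{(s+1)}\partial_{i,s},\qquad [\partial_{i,s},\partial]=\partial_{i,s-1}\quad(s\geq1).
\end{equation}

A \emph{place} is a prime divisor $S$ of some $V_k$, identified with its preimages in the higher jet spaces. We denote it by $v$, as we do the order of vanishing along $S$. Its \emph{weight} is $w_v=S\cdot\alpha$.

\begin{lemma}\label{lem:places}
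\begin{enumerate}
\item Every place has $w_v\geq0$.
\item For $a\in\cM^*$, almost all the numbers $w_v\,v(a)$ vanish, and $\sum_v w_v\,v(a)=0$.
\item If $t$ is a local equation of $S$ at a general point, then $\partial t$ does not vanish identically on $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The constant jets form a copy of $V$ in $V_k$, with normal bundle $T_V^{\oplus k}$. Take the first non-zero Taylor term, along this copy, of the canonical section of $\cO(S)$. It gives a non-zero section of some $\Omega_V^{\otimes j}\otimes\cO(S)|_V$.

(2) Only finitely many components of $\operatorname{div}a$ meet a given compact cycle representing $\alpha$, and $\operatorname{div}a$ is principal.

(3) Otherwise $\partial$ is tangent to $S$. So are the $\partial_{i,s}$ for large $s$. By \eqref{eq:bracket}, all the $\partial_{i,s}$ would then be tangent to $S$, which is absurd.
\end{proof}

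Let $K\subset\cM$ be a subfield containing $\C$ and stable under $\partial$. The \emph{places of $K$} are the places of positive weight that are non-trivial on $K$. Let $\cO_v\subset K$ be the valuation ring of such a place. It is stable under $\partial$. By (3), one has $v(\partial a)=v(a)-1$ whenever $v(a)\neq0$. So $K$ contains an element $t$ with $v(t)=1$, which we call a uniformizer, and $\partial t$ is a unit.

For a finite-dimensional $\C$-subspace $W\subset K$ containing $1$, we let $W^l$ be the span of the products of $l$ elements of $W$, and we put
\[ v(W)=\min_{a\in W}v(a)\leq 0,\qquad h(W)=-\sum_v w_v\,v(W)<+\infty. \]

\subsection{Adelic spaces}

An \emph{adelic space} is a $K$-vector space $E$ with an $\cO_v$-submodule $E_v$ for each place of $K$. We ask that each $E_v$ span $E$, and that each vector lie in almost all the $E_v$. We do not assume that $E_v$ is finitely generated. Subspaces, quotients and tensor products inherit such a structure. A linear map is \emph{integral} if it respects these modules.

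Suppose that $E$ has a finite basis $e$. For another basis $e'$, write $\bigwedge e=[e:e']\bigwedge e'$. We set
\[ \deg E=\sum_v w_v\sup_{e'\subset E_v}v([e:e'])\ \in\ \R\cup\{+\infty\}. \]
Almost all terms are non-negative, and the sum does not depend on $e$ by Lemma~\ref{lem:places}. If it is finite, every $E_v$ is finitely generated. The degree can only increase under an integral bijection. One has $\deg E=\deg E'+\deg(E/E')$ for every subspace $E'$. This is standard when the $E_v$ are finitely generated and almost all spanned by $e$, and the general case is an increasing limit of such cases. The \emph{slope} of $E\neq0$ is $\deg E/\dim E$.

We call a finite-dimensional $E$ \emph{$c$-positive} if all its non-zero quotients have slope at least $c$. This property passes to integral images, extensions and finite sums. Every finite-dimensional $E$ is a sum of lines, so it is $c$-positive for some $c\in\R$. We will use the following observation twice.
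\begin{equation}\label{eq:minimal}
\parbox{0.85\textwidth}{A non-zero subspace of slope $>c$, and of minimal dimension for this property, is $c'$-positive for some $c'>c$.}
\end{equation}
Indeed, $\deg-c\dim$ is non-positive on its proper subspaces. So on each non-zero quotient it is at least as large as on the space itself.

We also need the tensor product theorem in characteristic zero, for a field with a product formula and no archimedean place.

\begin{proposition}[{Chen-Moriwaki \cite[Chapter 7]{CM20}}]\label{prop:tensor}
Let $E$ be a finite-dimensional adelic space whose non-zero subspaces have slope at most $c$. Then the non-zero subspaces of $E^{\otimes b}$ have slope at most $bc$.
\end{proposition}

\subsection{K\"ahler differentials}

Let $\Omega_K$ be the space of K\"ahler differentials of $K$ over $\C$. The symbol $d$ refers to these abstract differentials, and not to differential forms on $V_k$: the dimension of $\Omega_K$ is the transcendence degree of $K$. We make it an adelic space by letting $\Omega_{K,v}$ be the span of the $a\,db$ with $a,b\in\cO_v$.

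\begin{lemma}\label{lem:neron}
Let $\C\subset F\subset K$ be a subfield. Assume that $v$ is trivial on $F$, or has a uniformizer in $F$. Then $\Omega_{K,v}\cap K\,dF$ is generated over $\cO_v$ by the $da$ with $a\in\cO_v\cap F$.
\end{lemma}

\begin{proof}
By N\'eron desingularization \cite{Sta}, an extension of discrete valuation rings of residue characteristic zero and ramification index one is a filtered colimit of smooth algebras. Apply this to $\cO_v\cap F\subset\cO_v$, or to $F[t]_{(t)}\subset \cO_v$ if $v$ is trivial on $F$. It shows that $\Omega_{\cO_v/\cO_v\cap F}$ is torsion free, which gives the claim.
\end{proof}

The Lie derivative $\nabla(a\,db)=\partial a\,db+a\,d(\partial b)$ preserves every $\Omega_{K,v}$. For a subspace $E\subset\Omega_K$, let $E^{[j]}$ be the span of $E,\nabla E,\dots,\nabla^jE$. The map $\nabla:E\to E^{[1]}/E$ is linear, integral and onto. By induction,
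\begin{equation}\label{eq:prolong}
\text{if $E$ is $c$-positive, then so is every $E^{[j]}$.}
\end{equation}

\section{Statement of the main results}\label{sec:statement}

Let $K_0\subset\cM$ be a finitely generated extension of $\C$, of transcendence degree $n$. Let $K_j$ be the field generated by the derivatives of order at most $j$ of its elements. We put
\[ K=\bigcup_jK_j,\qquad \Omega_j=K\,dK_j=\Omega_0^{[j]}\subset\Omega_K. \]
The next four propositions are proved in Section~\ref{sec:computations}.

\begin{proposition}[Jet differentials]\label{prop:jets}
One has $\deg(\Omega_j/\Omega_{j-1})\leq0$ for all large $j$.
\end{proposition}

\begin{proposition}[Local finiteness]\label{prop:finite}
If $E\subset\Omega_K$ has finite dimension, then $E_v$ is finitely generated for every place $v$ of $K$.
\end{proposition}

\begin{proposition}[Residues]\label{prop:residue}
If $E\subset\Omega_K$ has finite dimension and $\nabla E\subset E$, then $\deg E=0$.
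\end{proposition}

\begin{proposition}[Positive subspaces]\label{prop:positive}
If $P\subset\Omega_K$ is $c$-positive for some $c>0$, then the dimensions of the $P^{[j]}$ are bounded.
\end{proposition}

\begin{theorem}\label{thm:field}
Every finite-dimensional subspace of $\Omega_K$ has degree at most zero.
\end{theorem}

\begin{proof}
Otherwise \eqref{eq:minimal} gives a non-zero $c$-positive subspace $P$ with $c>0$. By Proposition~\ref{prop:positive}, some $P^{[j]}$ is stable under $\nabla$. Its degree is positive by \eqref{eq:prolong}, and zero by Proposition~\ref{prop:residue}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The map $\varphi$ embeds $K_0=\C(X)$ in $\cM$. Let $E=\Omega_0$. A differential on $X$ that is regular at the centre of a place $v$ belongs to $E_v$.

(1) Divide a non-zero section of $\Omega_X^{\otimes m}\otimes L$ by a rational section of $L$. The result spans a line in $E^{\otimes m}$ of degree at least $-\varphi^*L\cdot\alpha$. This degree is non-positive, by Theorem~\ref{thm:field} and Proposition~\ref{prop:tensor}.

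(2) Suppose that the centre of $v$ lies on $D$, so that $v$ is a component of $\varphi^*D$. Let $x_1,\dots,x_p$ be local equations of the components of $D$ through this centre. Write $x_i=t^{m_i}u_i$, with $u_i$ a unit of $\cO_v$. Then
\[ \frac{dx_i}{x_i}\equiv m_i\frac{dt}{t}\pmod{\Omega_{K,v}}. \]
Consider an element of $\Omega_X(\log D)\otimes\cO_v$ with coefficients $c_i$ on the $dx_i/x_i$. It lies in $E_v$ as soon as $\sum m_ic_i\equiv0\pmod t$. This condition has colength one. Summing over all places, we get
\[ \varphi^*(K_X+D)\cdot\alpha-(\varphi^*D)_{\mathrm{red}}\cdot\alpha\leq\deg E\leq 0. \qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A multiple of $K_X$ is the sum of an ample divisor $A$ and an effective divisor. If $\varphi$ has dense image, Theorem~\ref{thm:main} therefore gives $\varphi^*A\cdot\alpha\leq 0$ for every parabolic class $\alpha$. By Lemma~\ref{lem:examples}, this is contradicted in case (1) by the class of $C$, and in case (2) by an Ahlfors current of the entire curve.

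Now let $V=\C^r/\Lambda$ be a Cousin group. Let $\Lambda_\R$ be the real span of $\Lambda$ and $H=\Lambda_\R\cap i\Lambda_\R$. Since $V$ has no non-constant holomorphic function, $\Lambda_\R$ spans $\C^r$ over $\C$. Also $H$ has dense image in the compact torus $\Lambda_\R/\Lambda$, because a character of this torus that is trivial on $H$ extends holomorphically to $V$.

Let $(e_j)$ be a basis of $H$. Let $\chi\geq0$ be a smooth compactly supported function on $V$, of integral one and invariant under $\Lambda_\R$. The closed positive current $\chi\sum_j i\,e_j\wedge\bar e_j$ has a parabolic class $\alpha$, independent of $\chi$. An effective divisor of degree zero on $\alpha$ is tangent to $H$. It is then invariant under $\Lambda_\R$, hence tangent to $\C^r$, hence empty.

Let $\varphi:V\dashrightarrow X$ be Zariski dense, with $X$ arbitrary, and let $L\subset\Omega_X^p$ be an invertible subsheaf. By Theorem~\ref{thm:main}, $\varphi^*L\cdot\alpha\leq0$. So non-zero sections of $L^{\otimes m}$ pull back to sections without zeros, and their ratios are constant. Thus $\kappa(L)\leq 0$. This proves the last assertion, and with it case (3).
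\end{proof}

\begin{remark}\label{rem:C}
For an arbitrary entire curve, Jensen's formula is a substitute for the product formula. The residue theorem, on the other hand, acquires a boundary term $\int_{|z|=r}g\,dz$, where $g$ is a rational function of the jets of the curve. Nevanlinna theory controls the mean of $\log^+|g|$, but not that of $|g|$. We do not know how to bound this term.
\end{remark}

\section{Main computations}\label{sec:computations}

Steps 1 to 3 prove Proposition~\ref{prop:jets}. Steps 4 and 5 prove Propositions~\ref{prop:finite} and~\ref{prop:residue}. Steps 6 and 7 prove Proposition~\ref{prop:positive}.

\step{Step 1. Reduction to finitely many bases.}
Let $G_j=\Omega_j/\Omega_{j-1}$. Its dimension is the transcendence degree of $K_j$ over $K_{j-1}$. The maps $\nabla:G_j\to G_{j+1}$ are linear, integral and onto. For large $j$ they are therefore bijective, and $\dim G_j$ is a constant $r\leq n$. Fix such a $j\geq 1$, and a transcendence basis $y=(y_1,\dots,y_r)$ of $K_j$ over $K_{j-1}$. The chain rule gives derivations $\xi_0,\dots,\xi_r$ of $K_j$ such that
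\begin{equation}\label{eq:chain}
\partial a=\xi_0(a)+\sum_{i=1}^r\xi_i(a)\,\partial y_i\qquad(a\in K_j).
\end{equation}
Here $\xi_i=\partial/\partial y_i$ for $i\geq1$, and $\xi_0$ is the extension of $\partial|_{K_{j-1}}$ that kills $y$. Thus $K_{j+k}$ is generated over $K_j$ by the $\partial^sy_i$ with $1\leq s\leq k$. Counting transcendence degrees shows that these elements are algebraically independent over $K_j$.

Until the end of Step 3 we may assume $r\geq 1$. Let $\Sigma$ be a finite set of places containing the poles of the $y_i$. For each $v\in\Sigma$, let $e^v\subset (G_j)_v$ be a basis of $G_j$, and put $\Delta_v=[dy:e^v]$. By the definition of the degree, it suffices to prove
\begin{equation}\label{eq:goal}
\sum_{v\in\Sigma}w_v\,v(\Delta_v)\leq0 .
\end{equation}
Applying a power of $\nabla$ increases $j$ and leaves the $\Delta_v$ unchanged. So we may assume that every $v\in\Sigma$ has a uniformizer in $K_j$. By Lemma~\ref{lem:neron}, $(G_j)_v$ is then generated by differentials of elements of $\cO_v\cap K_j$. Expanding $\bigwedge e^v$, we can replace $e^v$ by $dy^v$ for a tuple $y^v\in(\cO_v\cap K_j)^r$, without decreasing $v(\Delta_v)$. Then $\Delta_v^{-1}=\det(\xi_{i'}y_i^v)_{1\leq i,i'\leq r}$.

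\step{Step 2. Elementary changes of coordinates.}
Consider the polynomial ring
\[ R=K_j[\tau,\ y_{i,s}\ ;\ 1\leq i\leq r,\ s\geq1], \]
where $\tau$ has weight $1$ and $y_{i,s}$ has weight $s$. Define a derivation $\delta$ of $R$ by
\[ \delta|_{K_j}=\tau\xi_0+\sum_iy_{i,1}\xi_i,\qquad\delta\tau=0,\qquad\delta y_{i,s}=y_{i,s+1}. \]
The substitution $\tau=1$, $y_{i,s}=\partial^sy_i$ maps $R$ to $K$ and turns $\delta$ into $\partial$. It is injective on each weighted homogeneous component.

For $v\in\Sigma$, put $y^v_{i,s}=\delta^sy^v_i$. Then $y^v_{i,s}$ is the sum of $\sum_{i'}\xi_{i'}(y_i^v)\,y_{i',s}$ and of a polynomial in $\tau$ and the variables of order less than $s$. So $\tau$ and the $y^v_{i,s}$ form another system of homogeneous coordinates of $R$. For a system of coordinates $z=(\tau,z_{i,s})$, we write $z^\mu$ for a monomial and $|\mu|$ for its number of factors.

We claim that one can pass from $y$ to each $y^v$ by finitely many changes $z\to z'$ of the following four types, in which the variables not mentioned are unchanged:
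\begin{enumerate}
\item[(a)] $z'_{i,s}=a_iz_{i,s}$ for all $i,s$, with $a_i^{\pm1}\in W$;
\item[(b)] $z'_{i,s}=z_{i,s}+az_{i',s}$ for one pair $i\neq i'$ and all $s$, with $a\in W$;
\item[(c)] $z'_{i,1}=z_{i,1}+a_i\tau$ for all $i$, with $a_i\in W$;
\item[(d)] $z'_{i,s}=z_{i,s}+\sum_{|\mu|\geq2}c_{i,s,\mu}z^\mu$ for all $i,s$, with $c_{i,s,\mu}\in W^{|\mu|-1}$.
\end{enumerate}
Here $W\subset K_j$ is one fixed finite-dimensional $\C$-subspace containing $1$.

Indeed, the linear part of the change from $y$ to $y^v$ is a product of changes (a), (b), (c). It remains to bound the coefficients in (d). The coefficient in $\delta^sa$ of a monomial with $p$ factors is an integral combination of the elements $\xi_{i_1}\cdots\xi_{i_p}(a)$. The $y_i^v$ lie in a finitely generated $\C$-algebra stable under the $\xi_i$: take generators of $K_j$ and invert a common denominator of their derivatives. In this algebra, $\xi_{i_1}\cdots\xi_{i_p}(y_i^v)$ has degree $O(p)$ in the generators. Rewriting the monomial after the linear change multiplies it by $p$ elements of a fixed finite set. As $p\leq2(p-1)$ for $p\geq2$, a large enough $W$ proves the claim.

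To each system $z$ in these chains we attach an element $\Delta(z)\in K_j^*$. We start from $\Delta(y)=1$, divide by $a_1\cdots a_r$ at each change (a), and do nothing at the other changes. Thus $\Delta(y^v)=\Delta_v$.

Let $M$ be an integer. Write $\mu_0$ for the exponent of $\tau$ in $z^\mu$, and put
\[ \mu_i=\sum_s\mu_{i,s},\qquad e(\mu)=\mu_0+\sum_{i=1}^r|\mu_i-M|. \]
Every elementary change satisfies
\begin{equation}\label{eq:change}
\Delta(z')^M\,z'^{\mu}\ \in\ \Delta(z)^M\sum_\nu W^{e(\mu)+e(\nu)}z^\nu .
\end{equation}
In case (a), the only coefficient is $\prod a_i^{\mu_i-M}$. In cases (b), (c), (d), the coefficient of $z^\nu$ lies in $W^p$, with $p=\mu_i-\nu_i$, $p=\nu_0-\mu_0$ and $p=|\nu|-|\mu|$ respectively. Each of these numbers is at most $e(\mu)+e(\nu)$.

\step{Step 3. The auxiliary jet differential.}
Fix $\epsilon>0$. For integers $k$ and $m$, put
\[ H_k=1+\frac12+\dots+\frac1k,\qquad M=\Big\lfloor\frac{mH_k}{rk+1}\Big\rfloor,\qquad N=\lfloor\epsilon M\rfloor. \]
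Let $\mu,\nu$ range over the monomials of weight $m$ in $\tau$ and the variables of order at most $k$. Let $\mathbb{E}$ denote the average over this set. The $\C$-vector spaces
\[ U(z)=\Delta(z)^M\bigoplus_\mu W^Nz^\mu\subset R \]
all have the same dimension $u$. We show that they nearly coincide.

Let $z\to z'$ be an elementary change, and let $\eta>0$. Let $U'\subset U(z')$ be the sum of the terms with $e(\mu)\leq\eta N$. By \eqref{eq:change}, both $U'$ and $U(z)$ are contained in
\[ U''=\Delta(z)^M\bigoplus_\nu W^{N+\lfloor\eta N\rfloor+e(\nu)}z^\nu . \]
Hence $U(z)\cap U(z')$ has codimension at most $\dim U''-\dim U'$ in each of the two spaces. For large $l$, $\dim W^l$ is a polynomial in $l$, say of degree $p$. So, as $m\to\infty$,
\[ \frac{\dim U'}{u}\geq1-\frac{\mathbb{E}(e/N)}{\eta},\qquad
\frac{\dim U''}{u}\leq(1+o(1))\ \mathbb{E}\big[(1+\eta+e/N)^p\big]. \]
By Lemma~\ref{lem:simplex}, every moment of $e/N$ tends to zero when $m\to\infty$ and then $k\to\infty$. Take $\eta$ small, then $k$ large, then $m$ large. Each codimension becomes an arbitrarily small fraction of $u$. The number of changes does not depend on $k$ or $m$, so the spaces $U(z)$ have a common non-zero element.

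Let $a\in K^*$ be the image of this element. For $v\in\Sigma$, all the $\partial^sy_i^v$ lie in $\cO_v$. Since our element belongs to $U(y^v)$, we get
\[ v(a)\geq M\,v(\Delta_v)+N\,v(W). \]
For $v\notin\Sigma$, the space $U(y)$ gives $v(a)\geq N\,v(W)$. The product formula yields
\[ \sum_{v\in\Sigma}w_v\,v(\Delta_v)\leq\epsilon\,h(W). \]
As $W$ does not depend on $\epsilon$, this proves \eqref{eq:goal} and Proposition~\ref{prop:jets}.

\step{Step 4. Places of positive weight are divisorial.}
Fix a place $v$ of $K$. Take $j$ so large that $E\subset\Omega_j$, that $K_j$ contains a uniformizer $t$, and that Step 1 applies. Put $\cO=\cO_v\cap K_j$. We first construct a derivation $\zeta$ of $\cO$ with $\zeta t=1$.

Let $B=K_j\oplus\bigoplus_iK_j\,\partial y_i$. If $a_0+\sum a_i\partial y_i\in B\cap\cO_v$, then $\sum a_i\,d(\partial y_i)$ lies in $(G_{j+1})_v$. This module is finitely generated, by Proposition~\ref{prop:jets}. So the $v(a_i)$ are bounded below for $i\geq1$, and then also for $i=0$. Hence $B\cap\cO_v$ is a free $\cO$-module, with some basis $c_0,\dots,c_r$. By \eqref{eq:chain}, we can write $\partial|_{\cO}=\sum c_i\zeta_i$, where the $\zeta_i$ are derivations of $\cO$. Since $\partial t$ is a unit, so is one of the $\zeta_it$. We take $\zeta=\zeta_i/\zeta_it$.

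Let $\kappa$ be the residue field of $\cO$. The Taylor expansion $a\mapsto\sum_l\overline{\zeta^la}\;t^l/l!$ embeds $\cO$ in $\kappa[[t]]$. It preserves the valuation and turns $\zeta$ into $d/dt$. As $K_j$ has finite transcendence degree, each series in the image satisfies an algebraic differential equation.

Let $p$ and $s$ be the transcendence degrees of $K_j$ and $\kappa$ over $\C$. Then $s\leq p-1$. Suppose that $s\leq p-2$. Let $W$ be spanned by $1$ and by $p$ algebraically independent elements of $\cO$, so that $\dim W^l\sim l^p/p!$. Fix an integer $C>h(W)/w_v$. By Lemma~\ref{lem:hurwitz}, the image of $W^l$ in $\kappa[[t]]/(t^{Cl})$ has dimension $O(l^{s+1}\log^sl)=o(l^p)$. For large $l$ we thus find a non-zero $a\in W^l$ with $v(a)\geq Cl$. But the product formula gives $w_v\,v(a)\leq l\,h(W)$, a contradiction.

So $s=p-1$. By a theorem of Zariski \cite[Lemma~2.45]{KM98}, $\cO$ is then the local ring of a prime divisor on a model of $K_j$. In particular $\Omega_{\cO/\C}$ is finitely generated. By Lemma~\ref{lem:neron}, so is $(\Omega_j)_v$, and hence $E_v$. This proves Proposition~\ref{prop:finite}.

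\step{Step 5. Residues.}
Let $E$ be stable under $\nabla$, of dimension $q\geq1$. Let $\omega$ generate $\bigwedge^qE$, and write $\nabla\omega=g\,\omega$. We first show that $g=\theta(\partial)$, for a closed meromorphic $1$-form $\theta$ on some $V_k$.

Let $U$ be a connected chart of $V$, and $\cM_U$ the analogue of $\cM$ for $U$. We view $E_U=E\otimes_K\cM_U$ as a subspace of $\Omega_{\cM_U}$. A derivation $\xi$ of $\cM_U$ acts on $\Omega_{\cM_U}$ by the contraction $\iota_\xi$ and by the Lie derivative $L_\xi$. Say that $\xi$ is \emph{characteristic} if $\iota_\xi E_U=0$ and $L_\xi E_U\subset E_U$. The identities
\[ L_{[\partial,\xi]}=[\nabla,L_\xi],\qquad \iota_{[\partial,\xi]}=\partial\circ\iota_\xi-\iota_\xi\circ\nabla \]
show that $[\partial,\xi]$ is characteristic if $\xi$ is.

A basis of $E$ can be written with finitely many functions, all defined on some $V_k$. We may assume the same of $\omega$. Then $\partial_{i,s}$ is characteristic for $s>k$, and by \eqref{eq:bracket} for all $s$. Since the contractions vanish, $L_\xi$ acts on $E_U$ in a way that is $\cM_U$-linear in the vector field $\xi$. So the formula $L_\xi\omega=\theta(\xi)\,\omega$ defines a meromorphic $1$-form $\theta$ on the part of $V_k$ over $U$. It is closed because the $\partial_{i,s}$ commute. It does not depend on the chart, and $\theta(\partial)=g$.

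Now let $v$ be a place of $K$. By Proposition~\ref{prop:finite}, $\omega=t^{\ell_v}\omega_v$ for an integer $\ell_v$ and a generator $\omega_v$ of $\bigwedge^qE_v$. By definition, $\deg E=\sum w_v\ell_v$. Since $\nabla$ preserves $E_v$, we have
\[ g\equiv\ell_v\,\frac{\partial t}{t}\pmod{\cO_v}. \]
Near a general point of the divisor $v$, the closed form $\theta$ has a primitive $\rho_v\log t+b$, where $\rho_v\in\C$ is its residue and $b$ is meromorphic. Thus $g=\rho_v\,\partial t/t+\partial b$. If $b$ had a pole along the divisor, $\partial b$ would have a pole of order at least two, by Lemma~\ref{lem:places}(3). So $b$ is regular there, and $\rho_v=\ell_v$. In the same way, $\rho_v=0$ at the places that are trivial on $K$.

Finally, represent $\alpha$ by a real combination of closed oriented surfaces mapped to $V_k$, which meet the polar divisor of $\theta$ transversally at smooth points. Stokes' formula gives $\sum_vw_v\rho_v=0$. Places of weight zero do not contribute, whatever the pole of $\theta$ along them. Hence $\deg E=0$, which proves Proposition~\ref{prop:residue}.

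\step{Step 6. An algebraicity criterion.}
Fix $\epsilon>0$. Let $\cE\subset\Omega_K$ be the union of the $(-\epsilon)$-positive subspaces. By \eqref{eq:prolong}, it is a subspace stable under $\nabla$. Hence the field $K^\circ=\{a\in K\,;\,da\in\cE\}$ is stable under $\partial$.

\begin{lemma}\label{lem:algebraic}
One has $\cE=K\,dK^\circ$.
\end{lemma}

\begin{proof}
Let $\cQ=\Omega_K/\cE$, and write $\bar da$ for the class of $da$.

(i) \emph{Every non-zero finite-dimensional $Q\subset\cQ$ has slope at most $-\epsilon$.} Lift $Q$ to a subspace $\widetilde Q\subset\Omega_K$ of the same dimension. Then $\deg Q$ is the supremum of the degrees of the $(\widetilde Q+F)/F$, for $(-\epsilon)$-positive $F$. If one of these quotients had slope $>-\epsilon$, it would contain a non-zero $(-\epsilon)$-positive subspace, by \eqref{eq:minimal}. The preimage of this subspace would lie in $\cE$, which is absurd.

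In particular every $Q_v$ is finitely generated. It is saturated, hence a direct summand, in $Q'_v$ for each finite-dimensional $Q'\supset Q$. As $\cQ$ has countable dimension, $Q_v$ is a direct summand of $\cQ_v$.

(ii) \emph{The map $\cE\to\bigwedge^2\cQ$ induced by $d$ is zero.} This map is linear and integral. It sends a $(-\epsilon)$-positive subspace into $\bigwedge^2Q$, for some finite-dimensional $Q$. By (i) and Proposition~\ref{prop:tensor}, all non-zero subspaces of $\bigwedge^2Q$ have slope at most $-2\epsilon$. So the image is zero.

(iii) Let $W\subset K$ be a finite-dimensional $\C$-subspace containing $1$. Let $Q$ be the span of $\bar dW$, with basis $\bar du_1,\dots,\bar du_s$. On the field $K_Q=\{a\,;\,\bar da\in Q\}$, define derivations $D_i$ by $\bar da=\sum D_ia\,\bar du_i$. By (ii), one has $\sum\bar d(D_ia)\wedge\bar du_i=0$. By Cartan's lemma, the $D_i$ preserve $K_Q$ and commute. Their field of constants is $K^\circ$.

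Let $a_1,\dots,a_p\in W^l$ be linearly independent over $K^\circ$. We claim that $p=O(l^s)$. Give $K^p$ its standard adelic structure, of degree zero, and put
\[ I_b=\Big\{c\in K^p\ ;\ \sum_jc_jD^\beta a_j=0\text{ for all }|\beta|<b\Big\}. \]
The intersection of the $I_b$ is defined over $K_Q$ and stable under the $D_i$. It is therefore spanned by vectors with entries in $K^\circ$, so it is zero. The formula
\[ c\longmapsto\sum_{i_1,\dots,i_b}\Big(\sum_jc_jD_{i_1}\cdots D_{i_b}a_j\Big)\,\bar du_{i_1}\otimes\dots\otimes\bar du_{i_b} \]
embeds $I_b/I_{b+1}$ in the symmetric tensors of $Q^{\otimes b}$.

Let us bound the poles of this embedding at a place $v$. Choose $a\in W$ with $v(a)=v(W)$. Let $\theta_1,\dots,\theta_b$ be linear forms $Q_v\to\cO_v$. By (i), they extend to $\cQ_v$, and so define derivations of $\cO_v$. For $c\in I_b$, all terms of order less than $b$ cancel in the Leibniz formula. So the value of the tensor on $\theta_1\otimes\dots\otimes\theta_b$ is
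\[ a^l\sum_jc_j\,\theta_1\cdots\theta_b(a_j/a^l). \]
This lies in $a^l\cO_v$ if $c\in\cO_v^p$. Put $r_b=\dim I_b/I_{b+1}$. By Proposition~\ref{prop:tensor},
\[ 0=\sum_b\deg(I_b/I_{b+1})\leq\sum_br_b\,\big(l\,h(W)-b\epsilon\big). \]
So the indices $b\leq2l\,h(W)/\epsilon$ account for at least half of $p=\sum r_b$. Since $r_b\leq\dim S^bQ$, the claim follows.

The claim shows that $K^\circ(W)$ has transcendence degree at most $s$ over $K^\circ$. Hence the surjection $(K\,dW+K\,dK^\circ)/K\,dK^\circ\to Q$ is bijective. As $W$ is arbitrary, the lemma follows.
\end{proof}

\step{Step 7. Proof of Proposition~\ref{prop:positive}.}
Apply Step 6 with $n\epsilon<c$. Then $P\subset\cE$. The space $\Omega_K$ is a finitely generated module over the Noetherian ring $K[\nabla]$, and so is its submodule $\cE$. By Lemma~\ref{lem:algebraic}, there is thus a finitely generated field $K'_0\subset K^\circ$ such that $\cE$ is the union of the spaces $\cE_j=(K\,dK'_0)^{[j]}$. Their dimensions are at most $nj+O(1)$, because $\cE_0$ lies in some $\Omega_i$.

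Let $K'$ be the differential field generated by $K_0'$. By Lemma~\ref{lem:neron}, the adelic space $\cE$ is obtained from $\Omega_{K'}$ by extension of scalars. This does not change degrees, since each place of $K$ is trivial on $K'$ or has a uniformizer there. Proposition~\ref{prop:jets}, applied to $K'$, therefore gives an index $j_0$ such that
\begin{equation}\label{eq:upper}
\deg(\cE_j/\cE_{j_0})\leq0\qquad(j\geq j_0).
\end{equation}

Choose a $(-\epsilon)$-positive space $F$ containing $P$ and $\cE_{j_0}$, and an index $j_1$ with $F\subset\cE_{j_1}$. Consider the filtration
\[ \cE_{j_0}\ \subset\ \cE_{j_0}+P^{[j]}\ \subset\ F^{[j]}\ \subset\ \cE_{j_1+j}. \]
Suppose that the dimensions of the $P^{[j]}$ are unbounded. Then they increase strictly, so $\dim P^{[j]}\geq j$. By \eqref{eq:prolong}, the first graded piece has degree at least $cj-O(1)$, and the second has degree at least $-\epsilon nj-O(1)$. The third has bounded dimension, as $F^{[j]}\supset\cE_{j_0+j}$. By \eqref{eq:prolong} again, it is $c'$-positive for some $c'$ independent of $j$. Altogether,
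\[ \deg(\cE_{j_1+j}/\cE_{j_0})\geq(c-n\epsilon)\,j-O(1). \]
For large $j$ this contradicts \eqref{eq:upper}, and the proof is complete.

\section{Annex. Two elementary estimates}\label{sec:annex}

\subsection{Moments on a simplex}
We keep the notation of Step 3.

\begin{lemma}\label{lem:simplex}
For each integer $p\geq1$, there is a constant $C$ depending only on $p$ and $r$ such that
\[ \limsup_{m\to\infty}\ \mathbb{E}\big[(e/M)^p\big]\leq C\,H_k^{-p}. \]
\end{lemma}

\begin{proof}
Put $q=rk+1$. As $m\to\infty$, the points $(\mu_0/m,\ s\mu_{i,s}/m)$ become uniformly distributed on the standard simplex of $\R^q$. This is the convergence of Riemann sums, as in the annex of \cite{Cad24}. A uniform point of this simplex can be written $(Z_0/Z,\ Z_{i,s}/Z)$, where $Z_0$ and the $Z_{i,s}$ are independent exponential variables of mean one and $Z$ is their sum. Moreover, $Z$ is independent of that point. In the limit,
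\[ \frac{\mu_0}{M}=\frac{q}{H_k}\,\frac{Y_0}{Z},\qquad\frac{\mu_i}{M}-1=\frac{q}{H_k}\,\frac{Y_i}{Z},\qquad\text{where}\quad Y_0=Z_0,\quad Y_i=\sum_s\frac{Z_{i,s}}{s}-\frac{H_k}{q}Z. \]
For $i\geq1$, the coefficients of $Y_i$ have sum zero, and the sum of their squares is at most $\sum s^{-2}<2$. So each cumulant of $Y_i$, and hence each moment, is bounded independently of $k$. The same is true of $Y_0$. By independence and Jensen's inequality,
\[ \mathbb{E}|Y_i|^p=\mathbb{E}|Y_i/Z|^p\cdot\mathbb{E}Z^p\geq q^p\,\mathbb{E}|Y_i/Z|^p. \]
The result follows by summing over $0\leq i\leq r$.
\end{proof}

\subsection{Formal solutions of differential equations}
The recursion in the next proof goes back to Hurwitz \cite{Hur89}.

\begin{lemma}\label{lem:hurwitz}
Let $\kappa$ be a field of finite transcendence degree $s$ over $\C$. Let $W\subset\kappa[[t]]$ be spanned over $\C$ by $1$ and by finitely many series, each of which satisfies a non-trivial algebraic differential equation over $\kappa[t]$. Then the image of $W^l$ in $\kappa[[t]]/(t^l)$ has dimension $O(l^{s+1}\log^sl)$ over $\C$.
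\end{lemma}

\begin{proof}
Let $x$ be one of the series, and $\vartheta=t\,d/dt$. Choose a relation $F(x,\vartheta x,\dots,\vartheta^qx)=0$, where $F$ is a non-zero polynomial over $\kappa[t]$ of minimal total degree. By minimality, the partial derivatives $F_i$ do not all vanish on $x$. Let $e$ be the least order in $t$ of the series $F_i(x,\dots,\vartheta^qx)$, and let $f_i\in\kappa$ be their coefficients of $t^e$.

Write $x=x_0+t^{e+1}z$, with $x_0\in\kappa[t]$ and $z=\sum_{l\geq1}z_lt^l$. Expand the relation around $x_0$ and divide it by $t^{2e+1}$. We obtain
\[ \pi(\vartheta)z=t\,G(t,z,\vartheta z,\dots,\vartheta^qz),\qquad\pi(\lambda)=\sum_if_i\,(\lambda+e+1)^i\neq0, \]
where $G$ is a polynomial over $\kappa$. The term not involving $z$ is divisible by $t$ because all the other terms are. So $\pi(l)z_l$ is an integral combination of products $c\,z_{l_1}\cdots z_{l_b}$, in which $c$ is a coefficient of $G$ and $l_1+\dots+l_b<l$.

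Consider the coefficients of $x_0$, $\pi$ and $G$, together with the $z_l$ such that $\pi(l)=0$, for all our series. These finitely many elements generate the function field of a projective manifold $Y$ of dimension at most $s$. Let $H$ be an effective divisor on $Y$ bounding their poles. Put $B_l=\operatorname{div}\pi(l)+H$ if $\pi(l)\neq0$, and $B_l=H$ otherwise. Each $B_l$ is effective and linearly equivalent to $H$. The divisors
\[ D_l=\sum_{i=1}^{l}\lfloor l/i\rfloor\,B_i \]
satisfy $D_l+D_{l'}\leq D_{l+l'}$ and $D_{l-1}+B_l\leq D_l$. When $\pi(l)\neq0$, the poles of $c/\pi(l)$ are bounded by $B_l$. By induction, the poles of $z_l$ are bounded by $D_l$.

The first $l$ coefficients of any element of $W^l$ therefore have poles bounded by $lH$ plus the sum of the divisors $D_l$ attached to our series. This divisor is linearly equivalent to $O(l\log l)$ times $H$. Its space of sections has dimension $O((l\log l)^s)$, which gives the result.
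\end{proof}

\end{document}
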